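# Lie theory for finite flat group schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal O_K$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with $p$ odd, perfect residue field and ramification index $e$. When $e<p-1$, we prove that connected finite flat group schemes over $\mathcal O_K$ are equivalent to connected finite flat Lie ring schemes, with no restriction on the nilpotency class. We show that this fails over every $\mathcal O_K$ with $e\ge p-1$. For $e<p-1$ we deduce a description of all finite flat group schemes by Lie algebras and finite groups.

*Mathematics Subject Classification:* 14L15, 11S20, 20D15.

*Keywords:* finite flat group schemes, Lazard correspondence, Breuil–Kisin modules, Wintenberger splitting.

## Introduction

Throughout, $p$ is an odd prime and $K$ is a complete discretely valued field of characteristic $0$, with perfect residue field $k$ of characteristic $p$ and absolute ramification index $e$. We write $W=W(k)$, $\sigma$ for its Frobenius, $C$ for the completion of $\overline K$, and $\Gamma_K=\mathrm{Gal}(\overline K/K)$. A *flat group* is a finite flat group scheme over $\mathcal O_K$, not assumed commutative. A *flat Lie ring* is a commutative flat group $L$ with a bi-additive morphism $L\times L\to L$ that is a Lie bracket. In both cases $\mathrm{gr}$ denotes the graded Lie ring of the lower central series. The terms of this series are the closures of those on $\overline K$-points.

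Commutative flat groups of $p$-power order are described by linear algebra. This is due to Fontaine and Laffaille [FL] for $e=1$, and to Breuil [Br] and Kisin [K] in general. When $e<p-1$, Raynaud [R] showed that they are determined by their generic fibres. Passing to non-commutative groups is partly a question about tensor products, because commutators are bilinear to first order. For $e=1$ and small weights, Dorat [D] proved that the Fontaine–Laffaille functor transports integral structures defined by tensors. A Lie bracket is such a structure, but a group law is not.

In nilpotency class less than $p$, Lazard's correspondence [Laz] bridges this gap, since its formulas apply to group schemes as they stand. Abrashkin [A] uses it in this range for local Galois groups. D'Addezio and van Hoften [DH] integrate Dieudonné–Lie algebras when the Campbell–Hausdorff series preserves the lattice. From class $p$ on, the series has $p$ in its denominators. It is natural to ask whether a Lie theory exists nevertheless.

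**Theorem 1.** *Suppose $e<p-1$. There is an equivalence of categories $\mathrm{Exp}$ from connected flat Lie rings to connected flat groups. It preserves orders and is the identity on commutative objects. It matches flat subrings with flat subgroups, and ideals with normal subgroups. There is a natural isomorphism of graded flat Lie rings $\mathrm{gr}\,\mathrm{Exp}(L)\simeq\mathrm{gr}\,L$.*

**Remark.** In class less than $p$, $\mathrm{Exp}$ is Lazard's functor (§3.3). Connected flat groups of every class already exist over $\mathbb Z_p$ (§6.1).

The bound on $e$ is exact.

**Theorem 2.** *Suppose $e\ge p-1$. There is a connected flat Lie ring $L$, of order $p^{2p+2}$ and class $p$, such that $\mathrm{gr}\,L(\overline K)$ is not equivariantly isomorphic to $\mathrm{gr}\,\Pi$ for any finite $p$-group $\Pi$ with an action of $\Gamma_K$.*

The proof of Theorem 1 starts from an idea of [D]: Wintenberger's splitting [W] makes functorial a construction that seems to depend on a basis. We first construct such a splitting for all $e<p-1$. It grades the module of $L$ in such a way that a homogeneous element occurs at most $e$ times in a nonzero bracket. Homogeneous elements can then be exponentiated one at a time, as root vectors are in a Chevalley group. The Frobenius does not respect the grading, but integrating it only requires inverting $(e+1)!$. Finally, a count of orders in free objects shows that every connected group is obtained.

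The splitting also parametrizes torsors, and this lets us treat groups that are not connected.

**Theorem 3.** *Suppose $e<p-1$ and $k$ algebraically closed. The category of all flat groups is equivalent to the category of triples $(\mathfrak m,\Delta,b)$ of Definition 13. Here $\mathfrak m$ is a graded Lie algebra of finite length over $W$ with a Frobenius structure, $\Delta$ is a finite group acting on $\mathfrak m$, and $b$ is a $1$-cocycle.*

Except in §4.3 and §6, we assume $k$ algebraically closed. Except in §1.2 and §6.2, we assume $e<p-1$.

## 1. Recollections

### 1.1. Generic fibres

By [R, §3.3], the functor $G\mapsto G(\overline K)$ is fully faithful on commutative flat groups of $p$-power order.

This remains true without commutativity. A $\Gamma_K$-stable subgroup of $G(\overline K)$ has a flat closure, which is normal if the subgroup is. Filtering by the lower central series shows that a homomorphism that is bijective on $\overline K$-points is an isomorphism. One applies this to the closure of a graph.

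We therefore identify a connected flat group with its Galois group of $\overline K$-points. These groups are stable under products, stable subgroups and quotients. A connected flat group has no $\mathcal O_K$-point other than $1$, since it cannot contain $\mathbb Z/p$.

### 1.2. Kisin modules and syntomic sheaves

Fix a uniformizer $\pi$, with minimal polynomial $E\in W[u]$. Put $\mathfrak S=W[[u]]$, with $\varphi(u)=u^p$. Let $R$ be the tilt of $\mathcal O_C$. A compatible system of $p$-power roots of $\pi$ gives a flat map $\mathfrak S\to W(R)$; let $\Gamma_\infty\subset\Gamma_K$ be its stabilizer. Normalize the valuation of $R$ by $v(u)=1$.

We use covariant conventions. A *Kisin module* is a finitely generated $\mathfrak S$-module $\mathfrak M$, killed by a power of $p$ and without $u$-torsion, together with a linear map $A:\mathfrak M\to\varphi^*\mathfrak M$ whose cokernel is killed by $E$. The map $A$ is injective. Put $\Psi=EA^{-1}$, and let $F:\mathfrak M\to\varphi^*\mathfrak M$ be the canonical semilinear map. Then
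$$T(\mathfrak M)=\{m\in\mathfrak M\otimes W(R): Am=Fm\}$$
is the $\Gamma_\infty$-module attached to $\mathfrak M[1/u]$ by Fontaine's tensor equivalence [F]. All our modules will be direct sums of modules $\mathfrak S/p^a$. This is automatic when $e<p-1$ (Proposition 7).

On the syntomic site of $\mathrm{Spf}\,\mathcal O_K$, let $\mathcal O$ be Breuil's sheaf $\mathcal O^{\rm cris}_{n,\pi}$, with $n$ large [Br, §2.3]. It is a sheaf of $\mathfrak S$-algebras, flat over $W/p^n$, with a Frobenius $\varphi$. It has an ideal $J$ such that $\mathcal O/J$ is the structure sheaf modulo $p^n$, and a divided Frobenius $\varphi_1:J\to\mathcal O$. The element $c=\varphi_1(E)$ is a unit. Put
$$\mathfrak p=\varphi^*\mathfrak M\otimes\mathcal O,\qquad \mathfrak q=A(\mathfrak M\otimes\mathcal O)+J\mathfrak p=\{x\in\mathfrak p:\Psi x\in J(\mathfrak M\otimes\mathcal O)\},$$
$$\varphi^0=c^{-1}(F\otimes\varphi_1)\circ\Psi:\ \mathfrak q\longrightarrow\mathfrak p .$$
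The two descriptions of $\mathfrak q$ agree because $\ker\Psi=\mathrm{im}\,A$ modulo $E$ and the structure sheaf is flat over $\mathcal O_K$. The same flatness shows that $\mathfrak p/\mathfrak q=\mathrm{coker}(A)\otimes\mathcal O/J$ is exact in $\mathfrak M$. Note that $\varphi^0\circ A=F\otimes\varphi$.

We use the following results of the commutative theory.

**Theorem 4.**

*(a) The map $1-\varphi^0:\mathfrak q\to\mathfrak p$ is an epimorphism. Its kernel is the flat group $G(\mathfrak M)$ attached to $\mathfrak M$ by the Breuil–Kisin equivalence between Kisin modules and commutative flat groups of $p$-power order. This equivalence and its inverse preserve short exact sequences.*

*(b) The map $\mathcal O(\mathcal O_{\overline K})\to A_{\rm cris}/p^n$ and the map $F$ identify $G(\mathfrak M)(\overline K)$ and $T(\mathfrak M)$ with the same $\Gamma_\infty$-submodule of $\varphi^*\mathfrak M\otimes A_{\rm cris}$.*

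*(c) Let $G(\mathfrak M)_{\mathcal O_C}\to G(\mathfrak M')_{\mathcal O_C}$ be a homomorphism over $\mathcal O_C$. The induced map $T(\mathfrak M)\to T(\mathfrak M')$ extends to a linear map $\mathfrak M\otimes W(R)\to\mathfrak M'\otimes W(R)$.*

Part (a) is [Br, Théorème 4.2.1.6], translated by [CL, Theorem 2.3.1]. The surjectivity is the vanishing of the sheaf of extensions in [Br, §4.1]. For (b), see [Br, §5.3], [K, §1.1] and [CL, §2.1]. Part (c) holds because $\mathfrak M\otimes W(R)$ is the Dieudonné module of the group over $\mathcal O_C$; see [Lau, §10], [ALB, §§5.1–5.2] and [MM].

A *pairing* is a linear map $\mathfrak M_1\otimes\mathfrak M_2\to\mathfrak M_3$ that commutes with $A$. Write it and its pullback by $\varphi$ as products. Then
$$\Psi(Am\cdot y)=m\cdot\Psi y,\qquad E\,\Psi(x\cdot y)=\Psi x\cdot\Psi y .$$
We also have $\varphi_1(jj')=p\,\varphi_1(j)\varphi_1(j')$ and $\varphi(E)=pc$. Applied to the generators of $\mathfrak q$, these identities show that a pairing maps $\mathfrak q\times\mathfrak q$ into $\mathfrak q$ and commutes with $\varphi^0$. It thus gives a bi-additive morphism of flat groups. By (b), this morphism induces the expected pairing on the $T(\mathfrak M_i)$.

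### 1.3. Bi-additive morphisms

Over a perfect field, the analogue of the next statement belongs to the multilinear Dieudonné theory of Pink and Hedayatzadeh [H].

**Proposition 5.** *Every bi-additive morphism $G(\mathfrak M_1)\times G(\mathfrak M_2)\to G(\mathfrak M_3)$ comes from a unique pairing.*

*Proof.* The map on $\overline K$-points gives a map $\mathfrak M_1\otimes\mathfrak M_2\to\mathfrak M_3[1/u]$ commuting with $A$. We must show that the image $N$ of
$$\mathfrak M_1\longrightarrow\mathrm{Hom}(\mathfrak M_2,\mathfrak M_3[1/u]/\mathfrak M_3)$$
is zero. Each element of $T(\mathfrak M_1)$ defines a homomorphism $G(\mathfrak M_2)\to G(\mathfrak M_3)$ over $\mathcal O_C$. By Theorem 4(c), it maps to zero in $N\otimes W(R)$. If $N\neq0$, then $N$ has a quotient $k$. We obtain a surjection $\mathfrak M_1\otimes R\to R/u$ that kills $T(\mathfrak M_1/p)$.

Let $X$ be the matrix of a basis of $T(\mathfrak M_1/p)$ in a basis of $\mathfrak M_1/p$. From $AX=\varphi(X)$ we get $\varphi(X^{-1})=X^{-1}A^{-1}$. Hence $p\,v(X^{-1})\ge v(X^{-1})-e$, where $v$ denotes the least valuation of an entry. So the cokernel of $X$ is killed by an element of valuation $e/(p-1)<1$, and it cannot map onto $R/u$. ∎

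## 2. A splitting of Kisin modules

A *type* is a periodic function $\xi:\mathbb Z\to\mathbb Z$. Its *shift* is $i\mapsto\xi(i+1)$. A *split module* consists of:

- a $W$-module of finite length $M=\bigoplus M_\xi$, graded by types;
- a $\sigma$-linear bijection $f$ of $M$ that shifts types;
- an element $g\in1+u^{-1}\mathrm{End}(M)[u^{-1}]$ that preserves, and acts trivially on the quotients of, some finite filtration of $M$ by graded $f$-stable submodules.

Morphisms are graded $W$-linear maps commuting with $f$ and $g$. Split modules form an abelian category with tensor products and internal Hom.

Let $u^\mu$ act on $M_\xi$ by $u^{\xi(0)}$. On $M((u))$ put
$$A=u^\mu g,\qquad F=f\otimes\varphi,$$
and use $F$ to identify $\varphi^*(M[[u]])$ with $M[[u]]$. We call $M$ *admissible* if $A$ and $EA^{-1}$ preserve $M[[u]]$. In that case $M[[u]]$ is a Kisin module and the types of $M$ take values in $[0,e]$. Subquotients of admissible modules are admissible.

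For $\xi$ of exact period $h$, let $M(\xi)$ be free over $W$ with basis $x,fx,\dots,f^{h-1}x$, where $x$ has type $\xi$ and $f^hx=x$. By Lang's theorem, every pair $(M,f)$ is a direct sum of modules $M(\xi)/p^a$. The simple split modules are the $M(\xi)/p$, with $g=1$.

**Lemma 6.** *Let $H$ be a split module whose types take values at most $p-2$. Put $d=g-u^{-\mu}F:H[[u]]\to H((u))$.*

*(i) The kernel of $d$ consists of the constants of type $0$ fixed by $f$ and $g$.*

*(ii) $H((u))=d(H[[u]])+u^{-1}H[u^{-1}]$.*

*Proof.* Let $\mathrm{pr}:H((u))\to H[[u]]$ remove the polar part.

First let $H$ be simple. If its type is $0$, then $d=1-F$ maps $H[[u]]$ onto itself, with kernel $H^{f=1}$. Otherwise $\mathrm{pr}\circ u^{-\mu}F$ is topologically nilpotent. Indeed, for $x\in H_\xi$ it sends $xu^j$ to $f(x)u^{pj-\xi(1)}$ or to $0$. The exponent increases if $j\ge1$, and it cannot remain $0$ forever because $\xi\neq0$. So $\mathrm{pr}\circ d$ is bijective.

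Part (ii) follows by induction on the length.

For (i), take a simple $H'\subset H$ and let $dx=0$. By induction, the image of $x$ modulo $H'$ is a constant of type $0$ fixed by $f$ and $g$. Lift it to $x_1\in H_0$ fixed by $f$. Then $y=x-x_1$ lies in $H'[[u]]$, and $dy=(1-g)x_1$ is polar. Thus $\mathrm{pr}(dy)=0$. By the simple case, $y$ is a constant of type $0$ fixed by $f$ and $g$. Hence $dy=0$ and $gx_1=x_1$. ∎

For $e=1$, the next result is a form of Wintenberger's theorem [W].

**Proposition 7.** *The functor $M\mapsto M[[u]]$ is an equivalence from admissible split modules to Kisin modules. Every pairing comes from a morphism of split modules $M_1\otimes M_2\to M_3$. The group $G(M[[u]])$ is connected if and only if $M_0=0$.*

*Proof.* Suppose that the types of $M$ are nonnegative and that those of $M'$ are at most $e$. A linear map $M[[u]]\to M'[[u]]$ commutes with $A$ exactly when it lies in the kernel of $d$ for $H=\mathrm{Hom}(M,M')$. Lemma 6(i) therefore gives full faithfulness and the assertion on pairings.

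By [R, §3.4], the simple commutative flat groups of $p$-power order are given by the irreducible tame representations with digits in $[0,e]$. They correspond to the modules $M(\xi)/p$ with $0\le\xi\le e$. Only $\xi=0$ gives an étale group, which proves the last assertion.

For essential surjectivity we use induction on the length. Let $\mathfrak E$ be an extension of $M[[u]]$ by $Z[[u]]$, with $Z$ simple, and suppose $p^n\mathfrak E=0$. Replace each summand $M(\xi)/p^a$ of $M$ by $M(\xi)/p^n$, and lift $g$ so that $A$ stays integral. The result $\widetilde M$ is a split module, because $\widetilde M/p=M/p$. It need not be admissible.

The pullback $\widetilde{\mathfrak E}$ of $\mathfrak E$ to $\widetilde M[[u]]$ splits as an $\mathfrak S$-module. Its matrix has the form
$$u^\mu\begin{pmatrix}1&a\widetilde g\\0&\widetilde g\end{pmatrix},\qquad a\in\mathrm{Hom}(\widetilde M,Z)((u)).$$
Changing the splitting by $x$ adds $dx$ to $a$. By Lemma 6(ii) we can make $a$ polar, and then $\widetilde{\mathfrak E}$ comes from a split module.

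The kernel of $\widetilde{\mathfrak E}\to\mathfrak E$ comes from the split module $\ker(\widetilde M\to M)$. By the first paragraph, its inclusion is a morphism of split modules. The cokernel of this morphism gives $\mathfrak E$. ∎

A *Lie datum* is a Lie algebra $\mathfrak m$ in split modules that is admissible and has $\mathfrak m_0=0$. Propositions 5 and 7 identify Lie data with connected flat Lie rings; the Lie identities can be checked on $\overline K$-points. If $h$ is a common period of the types of $\mathfrak m$, brackets of length greater than $eh$ vanish. So $\mathfrak m$ is nilpotent.

## 3. Construction of the functor

### 3.1. The group of a graded Lie ring

Fix a period $h$. Let $\Xi$ be the set of nonzero $h$-periodic types with values in $[0,e]$. The *weight* of $\xi$ is $\sum_{i\bmod h}\xi(i)$.

Let $\mathfrak n=\bigoplus_{\xi\in\Xi}\mathfrak n_\xi$ be a Lie algebra over $\mathbb Z_{(p)}$ whose bracket adds types, and so is zero when the sum leaves $\Xi$. For $i\in\mathbb Z/h$, let $D_i$ be the derivation equal to $\xi(i)$ on $\mathfrak n_\xi$. Put
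$$\mathfrak t=\bigoplus_i\mathbb Z_{(p)}D_i,\qquad\mathfrak s=\mathfrak t\ltimes\mathfrak n,\qquad\mathfrak a_i=\bigoplus_{\xi(i)>0}\mathfrak n_\xi .$$
Give $\mathfrak t$ weight $0$. Define $U(\mathfrak n)$ to be the group of automorphisms $\gamma$ of $\mathfrak s$ such that $\gamma-1$ strictly raises weights.

Suppose that $x\in\mathfrak n$ is homogeneous, or more generally lies in some $\mathfrak a_i$. Then any bracket in $\mathfrak s$ with more than $e$ entries $x$ vanishes. Hence
$$\exp x:=\sum_{j\le e}(\mathrm{ad}\,x)^j/j!$$
belongs to $U(\mathfrak n)$.

**Lemma 8.**

*(i) Order $\Xi$ by increasing weight. The map $(x_\xi)\mapsto\prod\exp x_\xi$ is a bijection $\prod\mathfrak n_\xi\to U(\mathfrak n)$. A Lie homomorphism $\alpha$ that preserves or shifts types induces a group homomorphism, with $\exp x\mapsto\exp\alpha(x)$. In particular $U$ preserves short exact sequences and does not depend on $h$.*

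*(ii) The map $\exp$ identifies $\mathfrak a_i$, with its Campbell–Hausdorff law, with $U(\mathfrak a_i)$. This group acts simply transitively on $D_i+\mathfrak a_i$.*

*(iii) If $\mathfrak n$ is abelian, then $U(\mathfrak n)=\mathfrak n$. Let $\mathfrak n=\mathfrak n^{(1)}\supset\mathfrak n^{(2)}\supset\cdots$ be graded ideals with $[\mathfrak n^{(a)},\mathfrak n^{(b)}]\subset\mathfrak n^{(a+b)}$. Then the $U(\mathfrak n^{(a)})$ satisfy the same inclusions, and on successive quotients the commutator induces the bracket.*

*Proof.* (i) Let $U_r$ consist of the $\gamma$ for which $(\gamma-1)\mathfrak t$ has weight at least $r$. For $\xi$ of weight $r$, the $\xi$-component of $(\gamma-1)|_{\mathfrak t}$ is a $1$-cocycle of $\mathfrak t$. Since some $\xi(i)$ is a unit, this cocycle is $[x_\xi,\,\cdot\,]$ for a unique $x_\xi\in\mathfrak n_\xi$. Thus $U_r/U_{r+1}$ is the weight $r$ part of $\mathfrak n$.

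An element fixing $\mathfrak t$ preserves types, because distinct types in $\Xi$ are distinct modulo $p$. Such an element is therefore $1$. This proves the bijection.

Extend $\alpha$ to $\mathfrak s$, fixing or shifting the $D_i$. A word $\gamma$ in exponentials and the corresponding word $\gamma'$ satisfy $\gamma'\alpha=\alpha\gamma$. If $\gamma=1$, then $\gamma'$ fixes $\mathfrak t$, so $\gamma'=1$.

(ii) A product of $e+1$ operators $\mathrm{ad}\,y$ with $y\in\mathfrak a_i$ is zero, so the Campbell–Hausdorff formula applies. Both bijections then follow by induction on the weight, since $D_i$ is invertible on $\mathfrak a_i$.

(iii) The abelian case is clear. Let $x\in\mathfrak n^{(a)}$ and $y\in\mathfrak n^{(b)}$ be homogeneous. Modulo $\mathfrak n^{(a+b+1)}$ they generate a Lie algebra of class at most $2$. For such an algebra, products of three adjoint operators vanish on $\mathfrak s$. So the commutator of $\exp x$ and $\exp y$ is $\exp[x,y]$ in the quotient. These exponentials generate the groups in question. ∎

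**Lemma 9.** *Let $\mathfrak n$ act on a $\mathbb Z_{(p)}$-module $V$. Suppose that a product of homogeneous operators vanishes whenever it has $p$ factors of the same type. Then $U(\mathfrak n)$ acts on $V$, and for homogeneous $x$ the element $\exp x$ acts by $\sum_{j<p}x^j/j!$.*

*Proof.* Let $\Lambda$ be the quotient of $\mathbb Z_{(p)}\langle X,Y\rangle$ by the monomials of degree at least $p$ in $X$ or in $Y$. Let $w\in\Lambda$ have constant term $1$, and suppose that its logarithm in $\Lambda\otimes\mathbb Q$ is a Lie polynomial.

We claim that $w$ is a product of exponentials of bihomogeneous Lie polynomials with coefficients in $\mathbb Z_{(p)}$. The lowest term of $w-1$ is a Lie polynomial. It is integral as such, because the free Lie algebra is a direct summand of the free associative algebra. Its bihomogeneous parts have zero $p$-th power, so their exponentials lie in $\Lambda$. Divide by them and repeat.

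Apply the claim to $\exp X\exp Y\exp(-X)\exp(-Y)$. Apply it also, modulo total degree $p$, to $\exp X\exp Y\exp(-X-Y)$. In $GL(V\oplus\mathfrak s)$ we find that homogeneous exponentials commute, and are additive on each type, up to products of exponentials of larger weight. So every element of the group they generate is an ordered product $\prod\exp x_\xi$. By Lemma 8(i), this group projects isomorphically onto $U(\mathfrak n)$. ∎

### 3.2. Integrating a section

Put $D=D_0$, $\mathfrak a=\mathfrak a_0$ and $\mathfrak n^0=\bigoplus_{\xi(0)=0}\mathfrak n_\xi$. Then $U(\mathfrak n)=U(\mathfrak a)\rtimes U(\mathfrak n^0)$. Let $\mathfrak d=\mathbb Z_{(p)}D\ltimes\mathfrak n$. The next statement handles maps that do not respect the grading.

**Proposition 10.** *Let $s:\mathfrak n^0\to\mathfrak n$ be a Lie homomorphism with $s(x)\equiv x$ modulo $\mathfrak a$. Suppose that for each $\xi$, every bracket in $\mathfrak n$ with more than $e$ entries in $s(\mathfrak n_\xi)$ vanishes. Then $U(\mathfrak n)\to U(\mathfrak n^0)$ has a unique homomorphic section $\widetilde s$ such that, for homogeneous $x$,*
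$$\widetilde s(\exp x)|_{\mathfrak d}=\sum_{j<p}(\mathrm{ad}\,s(x))^j/j! .$$
*It is functorial in $(\mathfrak n,s)$. For $b\in U(\mathfrak a)$, the section attached to $b\circ s$ is $b\,\widetilde s\,b^{-1}$.*

*Proof.* Let $\mathfrak n^0$ act on $\mathfrak d$ through $\mathrm{ad}\circ s$. The first operator in a product lands in $\mathfrak n$. So a product with $e+2$ factors of the same type vanishes. As $e+2\le p$, Lemma 9 gives a linear action $\rho$ of $U(\mathfrak n^0)$ on $\mathfrak d$.

Let $x$ be homogeneous and put $z=s(x)$. For $v\in\mathfrak d$, $w\in\mathfrak n$ and $i+j\ge p$, we have
$$[(\mathrm{ad}\,z)^iv,(\mathrm{ad}\,z)^jw]=0 .$$
For $i=0$ the second entry is already zero. For $i>0$ this is a bracket in $\mathfrak n$ with at least $p-1>e$ entries $z$. By the Leibniz rule, $\rho(\exp x)$ is therefore a Lie automorphism of $\mathfrak d$.

This automorphism sends $D$ into $D+\mathfrak a$. Let $a\in U(\mathfrak a)$ be the unique element with $aD=\rho(\exp x)D$. Then $a^{-1}\rho(\exp x)$ fixes $D$, so it preserves the eigenspaces of $D$ on $\mathfrak n$. On each eigenspace it agrees with $\exp x$ modulo larger eigenvalues. Hence $\rho(\exp x)=a\exp x$ on $\mathfrak d$.

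Taking products, we see that each $\rho(\gamma)$ is the restriction of an element $\widetilde s(\gamma)\in U(\mathfrak a)\gamma$. This element is unique by Lemma 8(ii). Uniqueness gives all the remaining assertions. ∎

### 3.3. The group scheme

Let $\mathfrak m=\mathfrak m^0\oplus\mathfrak a$ be a Lie datum. The rows of $g-1$ with $\xi(0)=0$ are both polar and integral, so they vanish. Thus $A\equiv1$ modulo $\mathfrak a$, and both $A$ and $\Psi$ preserve $\mathfrak a[[u]]$.

The map $A$ is a Lie automorphism of $\mathfrak m((u))$. So any bracket with more than $e$ entries in $A(\mathfrak m_\xi)$ vanishes. This multilinear identity survives extension of scalars to $\mathcal O$. Proposition 10 gives a homomorphism of sheaves
$$\widetilde A:U(\mathfrak m^0\otimes\mathcal O)\longrightarrow P:=U(\mathfrak m\otimes\mathcal O).$$

By §1.2, $\mathfrak q$ is a Lie subring of $\mathfrak p=\mathfrak m\otimes\mathcal O$, and $\varphi^0$ is a Lie homomorphism. Put $\mathfrak q^+=\mathfrak q\cap(\mathfrak a\otimes\mathcal O)$. Then
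$$\mathfrak q=\mathfrak q^+\oplus A(\mathfrak m^0\otimes\mathcal O),\qquad\varphi^0(\mathfrak q^+)\subset f(\mathfrak a)\otimes\mathcal O=\mathfrak a_{-1}\otimes\mathcal O .$$
Define a subgroup $Q\subset P$ and a map $\Phi:Q\to P$ by
$$Q=\exp(\mathfrak q^+)\rtimes\widetilde A\big(U(\mathfrak m^0\otimes\mathcal O)\big),\qquad\Phi\big(\exp(y)\,\widetilde A(\gamma)\big)=\exp(\varphi^0y)\,F(\gamma).$$
By Lemma 8, $\Phi$ is a homomorphism on each factor. It is a homomorphism on $Q$ because $\widetilde A(\exp x)$ acts on $\mathfrak q^+$ by the exponential of $\mathrm{ad}\,Ax$, and $\varphi^0(Ax)=Fx$. Finally put
$$\ell(q)=q^{-1}\Phi(q),\qquad\mathrm{Exp}(\mathfrak m)=\ell^{-1}(1).$$

**Proposition 11.** *The map $\ell:Q\to P$ is an epimorphism of sheaves. The sheaf $\mathrm{Exp}(\mathfrak m)$ is a connected flat group of order $p^{\mathrm{length}(\mathfrak m)}$, equal to $G(\mathfrak m[[u]])$ when $\mathfrak m$ is abelian.*

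*The functor $\mathrm{Exp}$ preserves products, injections, intersections and short exact sequences. It carries the lower central series to the lower central series, and it identifies the graded Lie rings.*

*Proof.* If $\mathfrak m$ is abelian, then $(Q,P,\Phi)=(\mathfrak q,\mathfrak p,\varphi^0)$ and Theorem 4(a) applies.

In general $(\mathfrak a\otimes\mathcal O)/\mathfrak q^+=\mathfrak p/\mathfrak q$ is exact in the underlying module. With Lemma 8, this shows that $P$ and $Q$ preserve products, injections, intersections and short exact sequences.

Choose a simple central sub-datum $\mathfrak z\subset\mathfrak m$. For $z\in Q(\mathfrak z)$ we have $\ell(qz)=\ell(q)\ell(z)$. By induction, $\ell$ is an epimorphism and $\mathrm{Exp}(\mathfrak m)\to\mathrm{Exp}(\mathfrak m/\mathfrak z)$ is a torsor under $\mathrm{Exp}(\mathfrak z)$. By flat descent, $\mathrm{Exp}(\mathfrak m)$ is a flat group. It is connected and has the stated order. Left exactness and a count of orders give exactness.

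Let $C^i\mathfrak m$ be the lower central series and put $\Pi^i=\mathrm{Exp}(C^i\mathfrak m)(\overline K)$. By Lemma 8(iii), the $\Pi^i$ form a central series whose commutator pairings come from the bracket. The pairing $\mathrm{gr}^1\mathfrak m\otimes\mathrm{gr}^i\mathfrak m\to\mathrm{gr}^{i+1}\mathfrak m$ is onto, and it remains onto under Fontaine's tensor equivalence. So $\Pi^{i+1}=[\Pi^1,\Pi^i]\,\Pi^{i+2}$. Induction gives $\Pi^i=(C^i\Pi^1)\,\Pi^{i+1}$ for all $i$, and hence $\Pi^i=C^i\Pi^1$. ∎

**Remark.** If $\mathfrak m$ has class less than $p$, then $\exp$ is defined on all of $\mathfrak p$ and identifies its Lazard group with $P$. In this case $Q=\exp\mathfrak q$ and $\Phi\circ\exp=\exp\circ\varphi^0$. So $\mathrm{Exp}$ extends Lazard's functor.

## 4. End of the proof of Theorem 1

Write $\Pi(\mathfrak m)=\mathrm{Exp}(\mathfrak m)(\overline K)$.

### 4.1. Subgroups and morphisms

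**Proposition 12.** *The map $\mathfrak h\mapsto\Pi(\mathfrak h)$ is a bijection from the sub-data of $\mathfrak m$ to the $\Gamma_K$-stable subgroups of $\Pi(\mathfrak m)$. Ideals correspond to normal subgroups. The functor $\mathrm{Exp}$ is fully faithful.*

*Proof.* The map is injective because it preserves intersections and orders.

Let $H$ be a proper stable subgroup. Since $\Pi(\mathfrak m)$ is a $p$-group, $H$ has proper image in $\Pi(\mathfrak m)^{\rm ab}=\Pi(\mathfrak m^{\rm ab})$. By the commutative theory, this image comes from a proper submodule of $\mathfrak m^{\rm ab}$. So $H\subset\Pi(\mathfrak m')$ for a proper ideal $\mathfrak m'$, and we conclude by induction on the length.

Suppose that $H$ is normal. The subgroup $\{(x,y):x^{-1}y\in H\}$ comes from a sub-datum $\mathfrak r\subset\mathfrak m\times\mathfrak m$ containing the diagonal. Then $\mathfrak r\cap(0\times\mathfrak m)$ is an ideal of $\mathfrak m$, and it gives $H$.

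The graph of an equivariant homomorphism $\Pi(\mathfrak m)\to\Pi(\mathfrak m')$ comes from a unique sub-datum $\mathfrak h\subset\mathfrak m\times\mathfrak m'$. The projection $\mathfrak h\to\mathfrak m$ is injective, and it is bijective by a count of lengths. So $\mathfrak h$ is the graph of a morphism. ∎

The essential image of $\mathrm{Exp}$ is thus stable under products, subgroups and quotients. It contains all commutative connected flat groups.

### 4.2. Essential surjectivity

Let $M$ be an admissible split module with $M_0=0$ and $h$-periodic types. The free Lie algebra on $M$, truncated above degree $eh$, is a split module. Its split ideals with admissible quotient are stable under intersection, so there is a smallest one. Call the quotient $\mathfrak f(M)$. It is a Lie datum with abelianization $M$. Every morphism from $M$ to a Lie datum extends to $\mathfrak f(M)$.

Let $\Pi\neq1$ be a connected flat group. We show by induction on its order that it lies in the image. Let $Z$ be a minimal nontrivial stable subgroup of its centre. Then $\Pi/Z\simeq\Pi(\mathfrak m)$ for some $\mathfrak m$. Let $M$ be the split module underlying $\mathfrak m$ and put $\mathfrak f=\mathfrak f(M)$. Using the surjection $\mathfrak f\to\mathfrak m$, form
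$$\Pi'=\Pi\times_{\Pi/Z}\Pi(\mathfrak f).$$
This is a connected flat group. It maps onto $\Pi$, and it is a central extension of $\Pi(\mathfrak f)$ by $Z$.

Suppose that $Z\subset[\Pi',\Pi']$. Then $\Pi'$ and $\Pi(\mathfrak f)$ have the same abelianization. The connected flat Lie ring $\mathrm{gr}\,\Pi'$ corresponds, by Propositions 5 and 7, to a Lie datum generated by $M$. This datum is a quotient of $\mathfrak f$. Therefore
$$|\Pi'|=|\mathrm{gr}\,\Pi'|\le p^{\mathrm{length}(\mathfrak f)}=|\Pi(\mathfrak f)|,$$
which is absurd.

By minimality of $Z$, it follows that $Z\cap[\Pi',\Pi']=1$. So $\Pi'$ embeds in $\Pi(\mathfrak f)\times\Pi'^{\rm ab}$. Hence $\Pi'$ lies in the image, and so does its quotient $\Pi$. This proves Theorem 1 for $k$ algebraically closed.

### 4.3. Perfect residue fields

Now let $k$ be perfect, and apply the above to the completed maximal unramified extension of $K$. The only choice in the construction is $\pi$, so $\mathrm{Exp}$ commutes with twisting by $\mathrm{Gal}(\overline k/k)$.

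A Lie datum has finite length, so it has a model over a finite extension $k'$ of $k$. The construction of §3 works over $k'$. It commutes with extension to $\overline k$, as one checks on a central series. Thus $\mathrm{Exp}$ carries models to models.

By §1.1, a morphism over $\overline k$ between two models is an inertia-equivariant map of finite Galois sets. It is therefore defined over a finite extension. By Galois descent, an object over $k$ is the same as an object over $\overline k$ with a semilinear action that agrees, on an open subgroup, with the action given by any model. This holds for groups and for Lie rings, and $\mathrm{Exp}$ matches the two notions. Theorem 1 follows. ∎

## 5. Torsors and non-connected groups

### 5.1. Description of the torsors

For a Lie datum $\mathfrak m$, put
$$\mathfrak b=\bigoplus_\xi\ \bigoplus_{0\le j<\xi(0)}\mathfrak m_\xi u^j,\qquad B(\mathfrak m)=\exp\mathfrak b\subset U(\mathfrak a[[u]]).$$
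Since $\mathfrak b$ is a Lie subalgebra, $B(\mathfrak m)$ is a group.

Let $b=\exp\beta\in B(\mathfrak m)$. Replacing $A$ by $b^{-1}A$ multiplies $g$ by $\exp(-u^{-\mu}\beta)$. This factor is $1$ plus a polar term, and it acts trivially on $\mathrm{gr}\,\mathfrak m$. We therefore get a new Lie datum $\mathfrak m^b$. By Proposition 10,
$$Q(\mathfrak m^b)=b^{-1}Qb,\qquad\Phi_{\mathfrak m^b}(q)=\Phi(bqb^{-1}).\tag{1}$$

**Definition 13.** A *triple* $(\mathfrak m,\Delta,b)$ consists of a Lie datum $\mathfrak m$, a finite group $\Delta$ acting on $\mathfrak m$ by graded $W$-linear Lie automorphisms that commute with $f$, and a map $b:\Delta\to B(\mathfrak m)$ such that
$$b_{\delta\delta'}=b_\delta\,\delta(b_{\delta'}),\qquad\delta A\delta^{-1}=b_\delta^{-1}A .$$
A morphism of triples is a morphism of Lie data together with a group homomorphism, compatible with the actions and with $b$.

Put $G=\mathrm{Exp}(\mathfrak m)$. For $b\in B(\mathfrak m)$ let
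$$X_b=\ell^{-1}(b)\,b=\{x\in Qb:\Phi(xb^{-1})=x\}.$$
By Proposition 11 and (1), this is a left torsor under $G$ and a right torsor under $\mathrm{Exp}(\mathfrak m^b)$.

**Proposition 14.** *Every left $G$-torsor over $\mathcal O_K$ is isomorphic to $X_b$ for a unique $b\in B(\mathfrak m)$, by a unique isomorphism.*

*Proof.* The automorphisms of $X_b$ are the $\mathcal O_K$-points of $\mathrm{Exp}(\mathfrak m^b)$. They are trivial by §1.1.

Suppose first that $\mathfrak m$ is simple, and so abelian. Torsors correspond to the extensions of $\mathbb Z/p$ by $G$ that are killed by $p$. By Proposition 7, these are given without repetition by the split modules
$$\mathfrak m\oplus k\varepsilon,\qquad f\varepsilon=\varepsilon,\quad A\varepsilon=\varepsilon+\beta\qquad(\beta\in\mathfrak b).$$
The fibre over $1$ is $\{x:\varphi^0(x-\beta)=x\}$, which is $X_{\exp\beta}$.

In general, take a simple central $\mathfrak z\subset\mathfrak m$. Then $B(\mathfrak m)$ is a central extension of $B(\mathfrak m/\mathfrak z)$ by $B(\mathfrak z)$. For $z\in B(\mathfrak z)$, multiplication identifies $X_{bz}$ with the twist of $X_b$ by $X_z$.

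Let $X$ be a torsor. By induction, $X$ becomes isomorphic to some $X_b$ modulo $\mathrm{Exp}(\mathfrak z)$. The local lifts of this isomorphism form a torsor $X_z$ under $\mathrm{Exp}(\mathfrak z)$. Then $X\simeq X_{bz}$.

Suppose $X_b\simeq X_{b'}$. By induction $b'=bz$ with $z\in B(\mathfrak z)$, and the isomorphism is the identity modulo $\mathrm{Exp}(\mathfrak z)$. It is thus a global section of $X_z$. So $z=1$. ∎

### 5.2. Proof of Theorem 3

Let $\mathcal A$ be the group of pairs $(b,\delta)$, where $\delta$ is a graded Lie automorphism commuting with $f$, $b\in B(\mathfrak m)$, and $\delta A\delta^{-1}=b^{-1}A$. The product is $(b,\delta)(b',\delta')=(b\,\delta(b'),\delta\delta')$.

By (1), the element $b\delta$ normalizes $Q$, and $\Phi$ turns conjugation by $b\delta$ into conjugation by $\delta$. Hence $X_b\delta$ is a $G$-bitorsor, and
$$X_b\delta\cdot X_{b'}\delta'=X_{b\,\delta(b')}\,\delta\delta'.\tag{2}$$
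To a triple we attach the flat group
$$\coprod_{\delta\in\Delta}X_{b_\delta}\,\delta\ \subset\ P\rtimes\Delta .$$
Its identity component is $G$ and its group of components is $\Delta$.

*Essential surjectivity.* As a left torsor, a $G$-bitorsor is a unique $X_b$. Its right action is then an isomorphism $G\to\mathrm{Exp}(\mathfrak m^b)$. By Theorem 1, this comes from a unique isomorphism $\delta:\mathfrak m\to\mathfrak m^b$. So every bitorsor is uniquely isomorphic to $X_b\delta$, for a unique $(b,\delta)\in\mathcal A$.

Take a flat group, and write its identity component as $\mathrm{Exp}(\mathfrak m)$. Its components are bitorsors. By (2), they define a homomorphism from the group of components to $\mathcal A$, that is, a triple. The isomorphisms between the components and the $X_{b_\delta}\delta$ respect multiplication, because they are unique.

*Full faithfulness.* A homomorphism between the groups of two triples induces $\alpha:\mathfrak m\to\mathfrak m'$ and $\eta:\Delta\to\Delta'$. On the component $\delta$, it identifies $X_{b'_{\eta(\delta)}}$ with the pushout of $X_{b_\delta}$, which is $X_{\alpha(b_\delta)}$. Proposition 14 shows that $b'_{\eta(\delta)}=\alpha(b_\delta)$ and that the map is $x\delta\mapsto\alpha(x)\eta(\delta)$. Compatibility with right multiplication, and the faithfulness of $\mathrm{Exp}$, give $\alpha\delta=\eta(\delta)\alpha$. So $(\alpha,\eta)$ is a morphism of triples, and it is the only one inducing the given homomorphism. ∎

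## 6. Examples

### 6.1. The unramified case

Take $e=1$ and $\pi=p$. The types are then the indicator functions of nonempty periodic subsets of $\mathbb Z$, and the ideal $\mathfrak a$ is abelian. Admissibility forces
$$Ay=(u-p)y\quad(y\in\mathfrak a),\qquad Ax=x+Nx\quad(x\in\mathfrak m^0),$$
where $N:\mathfrak m^0\to\mathfrak a$ is a $W$-linear Lie cocycle. Here $B(\mathfrak m)=\mathfrak a$, and the last condition of Definition 13 reads $N-\delta N\delta^{-1}=\mathrm{ad}\,b_\delta$. Thus, once $(\mathfrak m,f,\Delta)$ and a filtration lowered by $N$ are fixed, the equations on $(N,b)$ are linear.

For groups of large class, consider the cyclic quiver with $h\ge2$ arrows, indexed by $\mathbb Z/h$. Let $\mathfrak m$ be spanned over $k$ by the paths of length $1,\dots,h$, with longer paths set to zero. Its bracket is the commutator. Grade a path by its set of arrows, let $f$ be rotation, and take $N=0$. This Lie datum is defined over $\mathbb F_p$, and it has dimension $h^2$ and class $h$. So $\mathrm{Exp}(\mathfrak m)$ is a connected flat group over $\mathbb Z_p$ of order $p^{h^2}$ and class $h$.

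### 6.2. Proof of Theorem 2

Suppose $e\ge p-1$. Let $\mathfrak m$ have the $k$-basis $x_i$, $y_{j,i}$, where $i\in\mathbb Z/2$ and $1\le j\le p$. The only nonzero brackets of basis vectors are $[x_i,y_{j,i}]=-[y_{j,i},x_i]=y_{j+1,i}$ for $j<p$. Let $f$ exchange the two values of $i$, and put
$$Ax_0=x_0+y_{1,0},\qquad Ay_{j,0}=u\,y_{j,0},\qquad Ax_1=u\,x_1,\qquad Ay_{j,1}=u^{j-1}y_{j,1}.$$
Then $A$ is a Lie homomorphism. Its cokernel is killed by $u^{p-1}$, and hence by $E$. By §1.2 we obtain a flat Lie ring $L$ of order $p^{2p+2}$. It has no étale quotient, because $f^{-1}A$ is nilpotent modulo $u$. So $L$ is connected. For the rest of the proof we may take $k$ algebraically closed and restrict the Galois action to $\Gamma_\infty$.

*The Galois module.* Put $q=p^2$. Let $\lambda\in\mathbb F_q$ act by $\lambda$ in index $0$ and by $\lambda^p$ in index $1$. Then $L(\overline K)$ is a Lie algebra over $\mathbb F_q$. It has a basis $x,y_1,\dots,y_p$, with $x$ and $y_1$ in degree $1$, in which $[x,y_j]=y_{j+1}$ for $j<p$ and the other brackets vanish. It has class $p$ and is isomorphic to its graded Lie ring.

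Let $\omega:\Gamma_\infty\to\mathbb F_q^\times$ be the fundamental character given by $u^{1/(q-1)}$. The equation $Am=Fm$ shows that $\Gamma_\infty$ acts on $y_1$ by $\omega$, and on $x$ modulo $y_1$ by $\omega^p$. So it acts on $Y_j=\mathbb F_qy_j$ by $\omega^{1+p(j-1)}$.

Let $a$ and $b$ be the coordinates of $x$ on $x_0$ and $y_{1,0}$. The same equation gives
$$v(a)=p/(q-1),\qquad b^q-ub=a .$$
Hence $v(b)=1/(p(q-1))$, and wild inertia moves $x$. There is thus $\tau\in\Gamma_\infty$ that fixes every $y_j$ and satisfies $\tau x=x+\lambda y_1$ with $\lambda\neq0$.

*The contradiction.* Suppose that $\mathrm{gr}\,\Pi\simeq L(\overline K)$ equivariantly. Let $Y\subset\Pi$ be the inverse image of $Y_1\subset\Pi^{\rm ab}$. It is a stable normal subgroup, filtered with quotients $Y_1,\dots,Y_p$.

The characters of $Y_j\otimes_{\mathbb F_p}\overline{\mathbb F}_p$ are powers $\omega^n$, with $1\le n\le q-1$, where $n$ has digit sum $j$ in base $p$. This digit sum is subadditive modulo $q-1$. So there is no nonzero equivariant bi-additive map $Y_i\times Y_j\to Y_l$ with $l>i+j$. Likewise there is no nonzero equivariant additive map $Y_j\to Y_l$ with $l>j$.

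If $Y$ were not abelian, the leading term of its commutator would be a map of the first kind. So $Y$ is abelian. If $pY\ne0$, the leading term of multiplication by $p$ would be a map of the second kind. So $Y$ is an $\mathbb F_p$-vector space.

Let $t\in\Pi$ lift $x$, and let $\theta$ be conjugation by $t$ on $Y$. Then $\theta-1$ induces $\mathrm{ad}\,x$ on the graded pieces, so its kernel is $Y_p$. The element $t^p$ lies in $Y$ and commutes with $t$. Hence $t^p\in Y_p$, and $\tau(t^p)=t^p$.

On the other hand, $\tau t=yt$, where $y\in Y$ lifts $\lambda y_1$. Writing $Y$ additively, we get
$$\tau(t^p)-t^p=(1+\theta+\dots+\theta^{p-1})\,y=(\theta-1)^{p-1}y=\lambda y_p\neq0 .$$
This contradiction proves Theorem 2. ∎
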